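\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\1{{\bf 1}}
\def\wt{{\rm wt}\,}
\def\tr{{\rm tr}}
\def\id{{\rm id}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\sA{\mathcal A}
\def\sC{\mathcal C}
\def\pf{\noindent{\bf Proof:\ }}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Reflection positivity and moonshine]{Reflection positivity and the uniqueness of the moonshine vertex operator algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A chiral path integral attaches an amplitude to every closed Riemann surface. The amplitudes depend holomorphically on moduli and are compatible with degeneration, but no space of states is given. We prove that a reflection positive chiral path integral which is multiplicative under disjoint union is the partition function of a unitary holomorphic vertex operator algebra. Without multiplicativity it is an average of such partition functions, provided a growth condition holds in genus two. This condition is automatic when the torus amplitude is extremal. Hence a reflection positive path integral for chiral pure gravity can exist only if an extremal vertex operator algebra does. At central charge 24 it must be the partition function of the moonshine vertex operator algebra.
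\end{abstract}

\maketitle

\section{Introduction}

Frenkel, Lepowsky and Meurman \cite{FLM} conjectured that their moonshine vertex operator algebra $V^{\natural}$ is the only holomorphic vertex operator algebra (VOA) of central charge 24 with no vectors of weight one. Dong, Griess and Lam \cite{DGL} proved this for $C_2$-cofinite VOAs whose weight two space is the Griess algebra. Recently Dong, Jiang, Jing and Ren \cite{DJJR} removed the hypothesis on the weight two space.

These theorems start from a VOA. There is a second setting in which $V^\natural$ is expected to be unique, and in it no VOA is given. Witten \cite{W} proposed that pure gravity in three dimensions is described by extremal VOAs \cite{Ho} of central charge $24k$, the first being $V^{\natural}$. What gravity would supply, however, is only an amplitude $Z(X)$ for each closed Riemann surface $X$. Because of wormholes, $Z(X\sqcup Y)$ need not even equal $Z(X)Z(Y)$. One is therefore led to a question that goes back to Friedan and Shenker \cite{FS}: which systems of amplitudes come from a VOA?

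We consider the following conditions on $Z$, which are made precise in Section 3.

(a) $Z$ is a holomorphic modular form of weight $c/2$ on each moduli space of nodal curves, connected or not.

(b) A nodal curve has the same amplitude as its normalization, spheres may be discarded, and $Z(\emptyset)=1$.

(c) For surfaces $\Sigma_i$ with the same boundary, the matrix $Z(\overline\Sigma_i\#\Sigma_j)$ is positive semidefinite.

(d) $Z(X\sqcup Y)=Z(X)Z(Y)$.

We call $Z$ a {\it chiral path integral} of central charge $c$ if (a) and (b) hold. It is {\it reflection positive} if (c) holds and {\it multiplicative} if (d) holds. Throughout, $c$ is a positive multiple of 8, and holomorphic VOAs are strongly rational by definition.

\begin{thmm}\label{mt1}
A multiplicative, reflection positive chiral path integral of central charge $c$ is the partition function of a unitary holomorphic VOA of central charge $c$.
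\end{thmm}

In particular, positivity in higher genus forces the Fourier coefficients of the torus amplitude to be integers. In the second theorem we drop condition (d).

\begin{thmm}\label{mt2}
Let $Z$ be a reflection positive chiral path integral of central charge $c$. Assume that, for each $X$ of genus two, the amplitude of $n$ disjoint copies of $\overline X\sqcup X$ grows at most exponentially in $n$. Then
$$Z=\int_\Omega Z_\chi\,d\mu(\chi),$$
where $\mu$ is a probability measure on a compact space $\Omega$ and each $Z_\chi$ is the partition function of a unitary holomorphic VOA of central charge $c$.
\end{thmm}

Let $J_k$ be the polynomial in the modular function $j$ with
$$J_k=q^{-k}\prod_{m\geq2}(1-q^m)^{-1}+O(q).$$
A holomorphic VOA of central charge $24k$ is {\it extremal} if its character is $J_k$. For this torus amplitude no growth condition is needed.

\begin{thmm}\label{mt3}
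Let $Z$ be a reflection positive chiral path integral of central charge $24k$ with torus amplitude $J_k$. Then $Z$ is an average of partition functions of unitary extremal VOAs of central charge $24k$. In particular, such a VOA exists. If $k=1$, then $Z$ is the partition function of $V^{\natural}$.
\end{thmm}

So $V^\natural$ is characterized by modularity, positivity and the function $j-744$. Neither a vector space, nor an operator product, nor multiplicativity has to be assumed.

Let us compare these results with earlier work. Segal \cite{Se} axiomatized conformal field theory by amplitudes of surfaces with boundary, and Huang \cite{H1} showed that the genus zero axioms are equivalent to the notion of VOA. In both works the space of states is part of the data. The passage from a holomorphic VOA to modular forms in all genera is due to Codogni \cite{Co} and Carpi and Codogni \cite{CC}. They, and earlier Gaberdiel and Volpato \cite{GV}, ask how much of a given VOA can be recovered from these forms. Gaiotto and Yin \cite{GY} found genus two amplitudes extending $J_2$ and $J_3$ and regarded them as evidence for Witten's proposal. Theorem \ref{mt3} says what would turn such evidence into an existence proof.

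Several of our ideas come from other subjects. That reflection positivity produces finite dimensional state spaces is known for graph invariants, by Freedman, Lov\'asz and Schrijver \cite{FLS} and Szegedy \cite{Sz}. The decomposition of a gravitational path integral into multiplicative ones is the theory of $\alpha$-states, as presented by Marolf and Maxfield \cite{MM}. Integrality of traces under axioms of this kind appears in \cite{CDMW}, and the use of Doplicher--Roberts duality in that context has been advocated by McNamara and Wang.

The proof goes as follows. Taylor coefficients of $Z$ at nodal curves behave like contractions of tensors, and they define a symmetric tensor category. Positivity on antisymmetrizers makes its morphism spaces finite dimensional, so that the theorem of Doplicher and Roberts supplies the weight spaces (Section 4). Spheres then give a unitary VOA $V$ (Section 5). We prove $C_2$-cofiniteness by counting zeros of two-point functions at torsion points of the torus, and deduce rationality from a theorem of Wang and Yang (Section 6). For Theorem \ref{mt3} the main point is a compactness statement: a genus two form that vanishes to order greater than $k$ at the boundary cannot have nonnegative coefficients unless it is zero. The identification with $V^\natural$ uses \cite{DJJR}.

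We do not decide whether extremal VOAs exist for $k\geq2$. A conjecture of Lin and Pei \cite{LP} would exclude infinitely many $k$. By Theorem \ref{mt3}, any such obstruction also applies to reflection positive ensembles. We also do not know whether the growth condition in Theorem \ref{mt2} can be omitted in general.

\section{Notations}

We write $Y(u,z)=\sum_nu_nz^{-n-1}$. The following symbols are used throughout.

\medskip

$E$: the lattice VOA of $E_8^{c/8}$;

$D(X)$: the line of conformal blocks of $E$ on $X$, see Section 3;

$S_0,\ S_z,\ T_\tau$: standard spheres and tori, see Section 3;

$M_g$: the space of modular forms of genus $g$, see Section 3;

$f,\ \sC,\ \sA$: the evaluation of closed diagrams, the category of diagrams and the algebra of closed diagrams, see Section 4;

$\Psi(\Sigma)$: the amplitude of a curve with legs, see Section 4;

$U(\rho)$: the operator of a change of coordinate, see Section 5.

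\section{Conformal blocks and chiral path integrals}

A VOA $V$ is of {\it CFT type} if $V=\bigoplus_{n\geq0}V_n$ and $V_0=\C\1$. It is {\it $C_2$-cofinite} if the span $C_2(V)$ of the vectors $u_{-2}v$ has finite codimension. It is {\it strongly rational} if it is simple, self-contragredient, rational, $C_2$-cofinite and of CFT type. It is {\it holomorphic} if, in addition, $V$ is its only irreducible module. We normalize the invariant bilinear form by $(\1,\1)=1$. Following \cite{DL}, $V$ is {\it unitary} if it has an antilinear involutive automorphism $\theta$ for which $(\theta u,v)$ is a positive definite Hermitian form.

A {\it marked curve} is a compact complex curve $X$ with at most nodes, possibly disconnected or empty, together with distinct numbered smooth points. These points are called {\it legs}, and each carries the germ of a local coordinate. Let $D(X)$ be the space of conformal blocks of $E$ on $X$. If there are $n$ legs, a block is a linear form on $E^{\otimes n}$. On a component without legs one inserts $\1$ at an auxiliary point. The VOA $E$ serves only to carry the conformal anomaly: $D(X)^*$ is the $(c/2)$-th power of the Hodge line.

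A {\it rigged curve} is a marked curve with a block $\phi\in D(X)$. It is {\it closed} if it has no legs. We need the following standard facts \cite{TUY}, \cite{Z}, \cite{H1}, \cite{DGT}, \cite{Gu}.

\medskip

(B1) The space $D(X)$ is one dimensional, and $D(X\sqcup Y)=D(X)\otimes D(Y)$. These spaces form a holomorphic line bundle in any holomorphic family. Inserting $\1$ at a leg identifies $D(X)$ with the space for the curve with that leg forgotten.

Changing a coordinate $\eta$ to $\rho\circ\eta$ changes $\phi$ to $\phi\circ U_E(\rho)$. Here $U_E(\rho)=e^{-\e L(m)}$ when $\rho$ is the time $\e$ flow of $w^{m+1}\partial_w$, $m\geq0$. We always transport blocks in this way.

\medskip

(B2) Suppose that the coordinates $\eta,\eta'$ at two legs map disjoint neighborhoods, containing no other legs, onto discs of radii $r,r'$. For $|q|<rr'$ we can {\it sew} the legs by $\eta\eta'=q$. The series
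$$\phi_q=\sum_{n\geq0}q^n\sum_u\phi(\dots,u,\dots,u^\vee,\dots),$$
in which $u,u^\vee$ run over dual bases of $E_n$, converges to a holomorphic family of blocks. At $q=0$ this identifies the blocks on a nodal curve with those on its normalization. Several pairs of legs may be sewn simultaneously or in any order.

\medskip

(B3) The {\it reflection} $\overline\Sigma$ of a rigged curve $\Sigma$ has the conjugate complex structure, the conjugate coordinates, and the block $u\mapsto\overline{\phi(\theta u)}$. Reflection commutes with sewing and replaces $q$ by $\bar q$.

\medskip

On $\PP^1$, with affine coordinate $w$, the {\it standard block} is the one with value 1 on $\1\otimes\cdots\otimes\1$. Let $S_0$ be $\PP^1$ with legs $\infty,0$ and coordinates $1/w,w$. For $z\neq0$, let $S_z$ be $\PP^1$ with legs $\infty,z,0$ and coordinates $1/w,w-z,w$. Both are given their standard blocks, which are $(v',v)$ and $(v',Y(u,z)v)$ respectively.

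\medskip

(B4) Let $T_\tau=\C/2\pi i(\Z+\Z\tau)$, with flat coordinate $t$. By $w=e^t$, it is obtained by sewing the legs $\infty$ and $0$ of $\PP^1$ with $q=e^{2\pi i\tau}$. We give $T_\tau$ the sewn standard block multiplied by $q^{-c/24}$. For $\gamma\in SL_2(\Z)$, let $j(\gamma,\tau)$ be the usual automorphy factor. The isomorphism $t\mapsto t/j(\gamma,\tau)$ from $T_\tau$ to $T_{\gamma\tau}$ matches the two blocks up to a root of unity depending only on $\gamma$. This root of unity is 1 when $24$ divides $c$.

\begin{defn}\label{def}
A {\rm chiral path integral} of central charge $c$ is a complex valued function $Z$ on isomorphism classes of closed rigged curves, linear in the block, with the following properties.

{\rm (a)} $Z$ is holomorphic in holomorphic families.

{\rm (b)} $Z$ takes the same value on a nodal curve and on its normalization. Moreover $Z(\emptyset)=1$, and $Z(X\sqcup\PP^1)=Z(X)$ for the standard block on $\PP^1$.

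\noindent It is {\rm reflection positive} if the following also holds.

{\rm (c)} Let $\Sigma_1,\dots,\Sigma_r$ be smooth rigged curves with $n\geq0$ legs each, whose coordinates are defined on disjoint discs of radius greater than $1$. Let $\overline\Sigma_i\#\Sigma_j$ be obtained by sewing corresponding legs with $q=1$. Then the matrix $Z(\overline\Sigma_i\#\Sigma_j)$ is Hermitian and positive semidefinite.
\end{defn}

The {\it torus amplitude} is the function $Z(T_\tau)$. Let $M_g$ be the space of functions on connected closed rigged curves of arithmetic genus $g$ that are linear in the block and satisfy (a).

\begin{lem}\label{Mg}
The space $M_g$ is finite dimensional, and its elements are determined by their values on smooth curves. For $g\geq2$ they are also determined by the Taylor series obtained by sewing copies of $S_1$ along any one connected trivalent graph of genus $g$.
\end{lem}

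\pf Every nodal curve can be smoothed, so the values on smooth curves suffice. Hence $M_g$ embeds in the space of sections of a line bundle on the compact moduli stack $\overline{\mathcal M}_{g,3}$. The curves sewn along a trivalent graph fill a nonempty open subset of the connected moduli space of genus $g$. \qed

\medskip

We say that $Z$ is the {\it partition function} of a VOA $V$ if the following holds. Whenever a closed curve is sewn from spheres with M\"obius coordinates and standard blocks, its amplitude is the series in (B2) formed with the correlation functions and dual bases of $V$. By Lemma \ref{Mg}, at most one $Z$ is the partition function of a given $V$.

\section{Diagrams and integrality}

In this section $Z$ is a reflection positive chiral path integral.

A {\it diagram} is a finite collection of smooth rigged curves, called vertices, some of whose legs are joined in pairs by edges. The remaining legs are {\it free} and are numbered. Each edge and each free leg has a nonnegative integer {\it color}. A diagram is {\it closed} if it has no free legs.

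Let $G$ be a closed diagram whose edges $e$ have colors $n_e$. Sew each edge with a small parameter $q_e$. By (a), the amplitude of the resulting curve is holomorphic near $q=0$. We define
$$f(G)=\mbox{the coefficient of }\prod_eq_e^{n_e}\mbox{ in this amplitude.}$$
Two rules follow from (B2).

\medskip

(R1) Insert $S_0$ in an edge of color $n$, and color the two new edges by $n$ and $m$. Then $f$ is multiplied by $\delta_{nm}$. Indeed, sewing the new edges with $q_1$ and $q_2$ is the same as sewing the old edge with $q_1q_2$.

(R2) Replacing the coordinate $\eta$ by $\eta/r$ at a leg of color $n$ multiplies $f$ by $r^n$.

\medskip

Let $F$ and $G$ be diagrams whose free legs have the same colors. Let $F^*$ be the reflection of $F$, and let $F^*\#G$ be the result of joining corresponding free legs. We put $\<F,G\>=f(F^*\#G)$ and extend this sesquilinearly to linear combinations of diagrams.

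\begin{lem}\label{pos}
The form $\<\cdot,\cdot\>$ is positive semidefinite.
\end{lem}

\pf Fix finitely many diagrams and a small $\e>0$. Let $s$ assign a complex number of modulus one to each edge $e$ and each free leg $i$ of $F$. Form the rigged curve $\Sigma_F(s)$ by sewing each $e$ with parameter $\e^2s_e$ and replacing each free coordinate $\eta_i$ by $\eta_i/\e s_i$.

Then $\overline{\Sigma_F(s)}\#\Sigma_G(s')$ is sewn from the vertices of $F^*\#G$, with parameters $\e^2\bar s_e$, $\e^2s'_e$ and $\e^2\bar s_is'_i$. Let $s^F$ be the monomial whose exponents are the colors of $F$, and put $|F|=2\sum_en_e+\sum_in_i$. Cauchy's formula gives
$$\e^{|F|+|G|}\<F,G\>=\iint Z\big(\overline{\Sigma_F(s)}\#\Sigma_G(s')\big)\,s^F\,\overline{(s')^G}\,ds\,ds',$$
where $ds$ and $ds'$ are Haar probability measures. The kernel is continuous and, by (c), positive semidefinite. \qed

\medskip

We now define a category $\sC$. Its objects are finite sequences of colors. A morphism from $x$ to $y$ is a linear combination of diagrams with incoming free legs colored by $x$ and outgoing free legs colored by $y$, taken modulo the radical of $\<\cdot,\cdot\>$. An element of the radical contributes zero to every closed diagram. So joining legs gives a well defined composition, and disjoint union gives a tensor product.

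By (R1), the vertex $S_0$ provides the identity morphisms. It also provides evaluation and coevaluation morphisms that make each color self-dual. These are symmetric, because $w\mapsto1/w$ exchanges the legs of $S_0$. Permutations of legs and reflection make $\sC$ a symmetric tensor $*$-category. Closing up an endomorphism and applying $f$ defines a trace with
$$\tr(F^*G)=\<F,G\>.$$
This trace is positive and faithful by Lemma \ref{pos}.

Let $\sA=\End(\emptyset)$ be the commutative $*$-algebra of closed diagrams. Let $d_n\in\sA$ be $S_0$ with its two legs joined by an edge of color $n$. Then
\begin{equation}\label{torus}
Z(T_\tau)=\sum_{n\geq0}f(d_n)q^{n-c/24}.
\end{equation}

{\it From here to the end of Section 6 we assume that $Z$ is multiplicative.} Then $f$ is multiplicative as well, and $\sA=\C$.

\begin{lem}\label{fin}
All morphism spaces of $\sC$ are finite dimensional.
\end{lem}

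\pf Let $p\in\End(x)$ be a projection, that is, a self-adjoint idempotent. Let $A_m$ be the antisymmetrizer on $x^{\otimes m}$. Then $A_mp^{\otimes m}$ is a projection, so
$$0\leq\tr(A_mp^{\otimes m})=\frac1{m!}\sum_{\pi\in S_m}{\rm sgn}(\pi)(\tr\,p)^{\#\,{\rm cycles\ of}\ \pi}=\binom{\tr\,p}{m}.$$
As this holds for all $m$, the number $\tr\,p$ is a nonnegative integer.

Put $d=\tr(\id_x)$. The projection $A_{d+1}$ has trace zero, so it vanishes. For $F\in\End(x)$, close up the first $d$ factors in $A_{d+1}(F^{\otimes d}\otimes\id)=0$. This gives a polynomial equation for $F$ of degree $d$, whose leading term comes from the $(d+1)$-cycles. If $F$ is self-adjoint, it acts as a self-adjoint operator on the finite dimensional inner product space $\C[F]$. Hence it is a real linear combination of orthogonal projections.

It follows that a projection $p$ splits further unless $p\End(x)p=\C p$. Nonzero projections have trace at least one, so $\id_x=p_1+\cdots+p_r$ with $r\leq d$ and $p_i\End(x)p_i=\C p_i$. Let $F,G\in p_i\End(x)p_j$ with $F\neq0$. Then $FF^*$ is a nonzero multiple of $p_i$, and $F^*G\in\C p_j$. Computing $FF^*G$ in two ways gives $G\in\C F$. Thus $\dim\End(x)\leq d^2$.

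Finally, every morphism space is isomorphic to some $\Hom(\emptyset,x)$. If $G\neq0$ lies in this space, then $F\mapsto FG^*$ embeds it in $\End(x)$. \qed

\medskip

We recall the following theorem from \cite{DR} (see also \cite{Mu}).

\begin{thm}\label{DR}
A symmetric tensor $C^*$-category with conjugates, direct sums, subobjects and simple unit has a faithful symmetric tensor $*$-functor to finite dimensional $\Z/2$-graded Hilbert spaces.
\end{thm}

By Lemma \ref{fin} and the positivity of the trace, this applies to the completion of $\sC$ under direct sums and subobjects. Each object has a vanishing exterior power, so its image has no odd part. Let $V_n$ be the image of the color $n$, and set
$$V=\bigoplus_{n\geq0}V_n.$$
A smooth rigged curve $\Sigma$ with $r$ legs, colored in all possible ways, gives a linear form $\Psi(\Sigma)$ on $V^{\otimes r}$. It is linear in the block and compatible with disjoint unions and permutations of legs. For closed $\Sigma$ it equals $Z(\Sigma)$.

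\begin{prop}\label{Psi}
The forms $\Psi(\Sigma)$ have the following properties.

{\rm (1)} The form $(u,v):=\Psi(S_0)(u,v)$ is symmetric and nondegenerate, and the spaces $V_n$ are mutually orthogonal. There is an antilinear involution $\theta$ such that $(\theta u,v)$ is the inner product of $V$ and $\Psi(\overline\Sigma)(u)=\overline{\Psi(\Sigma)(\theta u)}$.

{\rm (2)} The value of $\Psi(\Sigma)$ on a fixed vector is holomorphic in holomorphic families.

{\rm (3)} The sewing formula of {\rm (B2)} holds with $\Psi$ and $V$ in place of $\phi$ and $E$, for $0<|q|<rr'$.

{\rm (4)} We have $V_0=\C\1$ with $(\1,\1)=1$, and inserting $\1$ at a leg is the same as forgetting that leg.
\end{prop}

\pf (1) In an orthonormal basis of $V_n$, the evaluation morphism has a symmetric matrix $b$. The coevaluation is its adjoint, so (R1) gives $b\bar b=1$. This matrix defines $\theta$. The last assertion says that the functor preserves $*$.

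(2), (3) By Lemma \ref{fin}, every linear form on a morphism space is the pairing with a linear combination of diagrams. So it suffices to check each statement after joining the legs to a fixed diagram. Statement (2) then follows from (a) and Cauchy's formula. Statement (3) is the Taylor expansion of a function holomorphic in $|q|<rr'$.

(4) Let $\Delta$ be $\PP^1$ with one leg of color 0 and the standard block, and let $\1\in V_0$ be its image. An edge of color 0 is a node. By (b), we may cut such an edge and forget its two legs. In particular, joining $\Delta$ to a leg forgets that leg. Hence $\Delta\Delta^*$ is the identity of the color 0, and $\Delta^*\Delta=1$. \qed

\section{The vertex operator algebra $V$}

We now make $V$ into a VOA, following the geometric method of \cite{H1}. The blocks of $E$ themselves satisfy (R2) and Proposition \ref{Psi}. So every computation below is also valid for $E$, and we use this to identify universal constants.

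Let $\rho$ be the germ of a coordinate at 0. Let $S_0^\rho$ be $S_0$ with its coordinate $w$ at 0 replaced by $\rho(w)$. Define $U(\rho):V\to\prod_nV_n$ by
$$(v',U(\rho)v)=\Psi(S_0^\rho)(v',v).$$

\begin{lem}\label{coord}
The operator $U(\rho)$ does not raise weights. Replacing a coordinate $\eta$ of $\Sigma$ by $\rho\circ\eta$ replaces $\Psi(\Sigma)$ by $\Psi(\Sigma)\circ U(\rho)$. There are operators $L(m)$, $m\geq0$, lowering weights by $m$, such that $U(\rho)$ is given by the same expression in the $L(m)$ as $U_E(\rho)$. The operator $L(0)$ is the grading.
\end{lem}

\pf Put $\rho_s(w)=\rho(sw)/s$. Rescaling the sphere and using (R2), we get
\begin{equation}\label{scale}
(v',U(\rho_s)v)=s^{\wt v-\wt v'}(v',U(\rho)v).
\end{equation}
The left side is holomorphic at $s=0$, which proves the first assertion.

The second assertion follows by sewing the leg $\infty$ of $S_0^\rho$ to $\Sigma$ with $q=1$. This is allowed because the disc around $\infty$ can have any radius. As a consequence, $U(\rho'\circ\rho)=U(\rho)U(\rho')$, just as for $E$.

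Suppose that $\rho(w)\equiv w$ modulo $w^{N+1}$. Then $\rho_s(w)=w+s^Ng(s,w)$ with $g$ holomorphic. Applying Proposition \ref{Psi}(2) to the family $w+s'g(s,w)$ gives $U(\rho_s)=1+O(s^N)$. By (\ref{scale}), $U(\rho)-1$ lowers weights by at least $N$. So on each $\bigoplus_{i\leq n}V_i$, the operator $U(\rho)$ depends only on a finite jet of $\rho$.

Define $L(m)$ by requiring that the time $\e$ flow of $w^{m+1}\partial_w$ act as $e^{-\e L(m)}$. It lowers weights by $m$ by (\ref{scale}), and $L(0)$ is the grading by (R2). Since every jet is a finite product of such flows, the lemma follows. \qed

\medskip

For $m>0$, let $L(-m)$ be the adjoint of $L(m)$ for the form $(\cdot,\cdot)$. Define
$$(v',Y(u,z)v)=\Psi(S_z)(v',u,v),\qquad\omega=L(-2)\1.$$

\begin{lem}\label{va}
$(V,Y,\1)$ is a vertex algebra with translation operator $L(-1)$.
\end{lem}

\pf By (R2), $(v',Y(u,z)v)$ is a multiple of $z^{\wt v'-\wt u-\wt v}$. So $Y(u,z)=\sum_nu_nz^{-n-1}$, where $u_n$ has degree $\wt u-n-1$. By Proposition \ref{Psi}(4), $Y(\1,z)=\id$.

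If we forget the leg 0 of $S_z$ and translate by $-z$, we obtain $S_0$ with the coordinate $1/(w+z)$ at $\infty$. Lemma \ref{coord} then gives
$$Y(u,z)\1=e^{zL(-1)}u.$$

Next consider the sphere with legs $\infty,z+a,a$, for small $a$. Translating shows that its amplitude is $(v',e^{aL(-1)}Y(u,z)v)$. Sewing shows that its amplitude is $(v',Y(u,z+a)e^{aL(-1)}v)$. Hence $[L(-1),Y(u,z)]=\partial_zY(u,z)$.

It remains to prove locality. Let $G(z_1,z_2)$ be the amplitude of the sphere with $v',u,u',v$ inserted at $\infty,z_1,z_2,0$. It is holomorphic when these four points are distinct. By Proposition \ref{Psi}(3), it has the expansions
$$(v',Y(u,z_1)Y(u',z_2)v),\qquad(v',Y(u',z_2)Y(u,z_1)v)$$
in the domains $|z_1|>|z_2|$ and $|z_2|>|z_1|$ respectively. Near $z_1=z_2$ it equals $(v',Y(Y(u,z_1-z_2)u',z_2)v)$, so its pole there has order at most $N=\wt u+\wt u'$. Thus $(z_1-z_2)^NG$ is holomorphic on $(\C^\times)^2$ and has a unique Laurent expansion. This gives $(z_1-z_2)^N[Y(u,z_1),Y(u',z_2)]=0$. \qed

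\begin{prop}\label{voa}
$(V,Y,\1,\omega)$ is a simple unitary VOA of CFT type and central charge $c$, and $Z$ is its partition function.
\end{prop}

\pf Let $\Delta_\e$ be the sphere with one leg at $\infty$, whose coordinate is $1/w$ followed by the time $-\e$ flow of $w^3\partial_w$. By Lemma \ref{coord}, its amplitude is the pairing with
$$e^{\e L(-2)}\1=\1+\e\omega+O(\e^2).$$
For small $\e$, sew $\Delta_\e$ to the middle leg of $S_z$ with $q=1$. The result is a holomorphic family of spheres with two legs, equal to $S_0$ at $\e=0$. So it is obtained from $S_0$ by coordinate changes $\alpha_\e,\beta_\e$ at the two legs and by multiplying the block by a scalar $g(\e)$. Hence
$$(v',v)+\e(v',Y(\omega,z)v)+O(\e^2)=g(\e)\big(U(\alpha_\e)v',U(\beta_\e)v\big).$$
Differentiating at $\e=0$ gives
$$Y(\omega,z)=a(z)\,\id+\sum_{m\in\Z}a_m(z)L(m),$$
with scalars $a(z),a_m(z)$ that do not depend on $Z$. The same identity holds in $E$, where these operators are linearly independent. Therefore $Y(\omega,z)=\sum_mL(m)z^{-m-2}$.

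In particular, $\omega_0$ is the translation operator and $\omega_1$ is the grading. Since $V_0=\C\1$, skew symmetry gives $\omega_2\omega=0$. So $\omega$ is a conformal vector of central charge $2(\omega,\omega)$. The number $(\omega,\omega)$ is the coefficient of $\e\e'$ in the amplitude of the sphere sewn from $\Delta_\e$ and $\Delta_{\e'}$. By (b), this amplitude is the same as for $E$. So the central charge is $c$.

The map $w\mapsto1/w$ takes $S_z$ to $S_{1/z}$ with the outer legs exchanged and with a new coordinate at the middle leg. By Lemma \ref{coord} we obtain, as in $E$,
$$(v',Y(u,z)v)=\big(Y(e^{zL(1)}(-z^{-2})^{L(0)}u,z^{-1})v',v\big).$$
Thus the form is invariant. It is nondegenerate and $V_0=\C\1$, so $V$ is simple and self-contragredient.

We have $\overline{S_z}\cong S_{\bar z}$ and $\overline{\Delta_\e}\cong\Delta_{\bar\e}$. By Proposition \ref{Psi}(1), $\theta$ is then an antilinear automorphism, and $V$ is unitary. The last assertion is Proposition \ref{Psi}(3). \qed

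\section{$C_2$-cofiniteness and rationality}

Let $F(u;\tau)$ be the amplitude of $T_\tau$ with $u$ inserted at 0. Let $F(u,v;t,\tau)$ be its amplitude with $u$ at $t$ and $v$ at 0. In both cases we use flat coordinates. The second function is holomorphic for $t\notin2\pi i(\Z+\Z\tau)$ and is elliptic in $t$. By (B4) and (R2),
\begin{equation}\label{mod}
F\big(u,v;t/j(\gamma,\tau),\gamma\tau\big)=\sigma(\gamma)\,j(\gamma,\tau)^{\wt u+\wt v}F(u,v;t,\tau)
\end{equation}
for a root of unity $\sigma(\gamma)$.

Let $U=U(\log(1+w))$, and put $q_1=e^t$, $q_2=q/q_1$. Sewing in two ways gives
\begin{align}
F(u,v;t,\tau)&=q^{-c/24}\,{\rm Tr}_V\,Y(Uv,1)q_1^{L(0)}Y(Uu,1)q_2^{L(0)},\label{neck}\\
F(u,v;t,\tau)&=\sum_nF(u_nv;\tau)\,t^{-n-1}.\label{ope}
\end{align}
The first formula holds for $|q_1|,|q_2|<1$, and the second for small $t\neq0$.

\begin{lem}\label{c2}
If $h>c/2$, then $V_h\subset C_2(V)$.
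\end{lem}

\pf Let $N$ be the orthogonal complement of $C_2(V)$. It is graded and stable under $\theta$. We have $L(-m)V\subset C_2(V)$ for $m=1$ and for $m\geq3$, and $L(-2)$ preserves $C_2(V)$. So $L(2)$ preserves $N$, and the other $L(m)$ with $m>0$ annihilate $N$. In particular, $U$ acts on $N$ as $e^{sL(2)}$ for some real constant $s$.

Let $x\in N$ be homogeneous, and suppose that $\wt a+\wt b<\wt x$. Then $(x,Y(a,1)b)=0$, because the only term that can contribute is $a_nb$ with $n\leq-2$. Now exchange the legs $\infty$ and $1$ of $S_1$ by a M\"obius transformation. The resulting coordinate changes multiply $x$ by a scalar and do not raise the weights of $a$ and $b$. Hence
\begin{equation}\label{van}
(a,Y(x,1)b)=0\qquad\mbox{if }\ \wt a+\wt b<\wt x.
\end{equation}

Suppose that $x\in N$ is nonzero of weight $h$, and put $y=\theta x$. Let $\wp$ be the Weierstrass function of $T_\tau$. It has weight 2, and it is a power series in $q_1,q_2$ with constant term $1/12$. Define
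$$H(t,\tau)=F\big(e^{-12s\wp L(2)}x,\ e^{-12s\wp L(2)}y;\ t,\tau\big).$$
This is a finite sum. It is elliptic in $t$ and satisfies (\ref{mod}) with weight $2h$.

We first show that $H\neq0$. The vectors $L(2)^ix$ and $L(2)^iy$ are quasi-primary, and $\wp\sim t^{-2}$ as $t\to0$. So (\ref{ope}) gives
$$\lim_{t\to0}t^{2h}H(t,\tau)=(-1)^hF(\1;\tau)\sum_{i\geq0}\frac{(12s)^{2i}}{(i!)^2}\|L(2)^ix\|^2,$$
which is not identically zero.

Next we expand $H$ by (\ref{neck}). Put $\xi=s(1-12\wp)$, a power series in $q_1,q_2$ without constant term. Then
$$q^{c/24}H=\sum_{i,l\geq0}\frac{\xi^{i+l}}{i!\,l!}\,{\rm Tr}_V\,Y(L(2)^ly,1)q_1^{L(0)}Y(L(2)^ix,1)q_2^{L(0)}.$$
By (\ref{van}), the trace in the term $(i,l)$ involves only monomials $q_1^mq_2^n$ with $m+n\geq h-2\min(i,l)$. Therefore every monomial of $q^{c/24}H$ has total degree at least $h$.

Let $p$ be an odd prime. For the $p^2-1$ nonzero pairs $(\alpha,\beta)\in(p^{-1}\Z/\Z)^2$, put
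$$H_{\alpha,\beta}(\tau)=H\big(2\pi i(\alpha\tau+\beta),\tau\big).$$
These functions are holomorphic on the upper half plane. Up to roots of unity, $SL_2(\Z)$ permutes them transitively in weight $2h$. For $0\leq\alpha<1$, the order of $H_{\alpha,\beta}$ in $q$ at infinity is at least
$$h\min(\alpha,1-\alpha)-c/24.$$
For $\alpha>0$ this follows from the previous paragraph. For $\alpha=0$ it follows by sewing the legs $\infty$ and $0$ of a sphere with four legs.

So the product of all the $H_{\alpha,\beta}$ has weight $2h(p^2-1)$ and order at least $(p^2-1)(h/4-c/24)$. If the product is nonzero, the valence formula gives $h/4-c/24\leq h/6$, that is, $h\leq c/2$. Thus, when $h>c/2$, one of the $H_{\alpha,\beta}$ vanishes, and by transitivity they all do. As $p$ varies, these torsion points are dense. Hence $H=0$, a contradiction. \qed

\medskip

We shall use the following result of Wang and Yang \cite[Main Theorem 6.22]{WY}.

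\begin{thm}\label{WY}
Let $V$ be a simple $C_2$-cofinite VOA. Suppose that the $S$-transform of the one-point trace function of $V$ is a linear combination of the one-point trace functions of the irreducible $V$-modules. Then $V$ is rational.
\end{thm}

\begin{prop}\label{hol}
$V$ is a holomorphic VOA.
\end{prop}

\pf By Lemma \ref{c2}, $V$ is $C_2$-cofinite. The operator $U$ carries the usual grading to Zhu's grading, and $F(u;\tau)$ is Zhu's trace function of $Uu$ on $V$. By (\ref{mod}) with $v=\1$, this trace function is an eigenvector of $S$. So $V$ is rational by Theorem \ref{WY}.

The trace functions of the irreducible modules of a strongly rational VOA are linearly independent \cite{Z}. Each of them occurs with nonzero coefficient in the $S$-transform of the trace function of $V$ \cite{H2}. Hence $V$ is the only irreducible module. \qed

\section{Proof of the main theorems}

\noindent{\bf Proof of Theorem \ref{mt1}:} Combine Propositions \ref{voa} and \ref{hol}. \qed

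\bigskip

From now on $Z$ is reflection positive but need not be multiplicative. The algebra $\sA$ has the inner product $f(a^*b)$ and acts on itself by multiplication. We call an element {\it bounded} if it acts by a bounded operator. The bounded elements form a $*$-subalgebra.

For $0\neq a\in\sA$, put
$$f_a(G)=f(a^*aG)/f(a^*a).$$
Then $G$ is bounded if and only if $\sup_a|f_a(G)|<\infty$. Applying Lemma \ref{pos} to $a\sqcup F$, we get
\begin{equation}\label{loc}
f_a(F^*\#F)\geq0
\end{equation}
for every linear combination $F$ of diagrams with the same free legs.

The {\it genus} of a connected closed diagram is the genus of the sewn curve. Let $\sA_g\subset\sA$ be the span of the connected closed diagrams of genus $g$. Let $\Theta(l,m,n)\in\sA_2$ be the diagram $S_1^*\#S_1$, in which the edges at $\infty,1,0$ have colors $l,m,n$.

\begin{lem}\label{Ag}
There is a linear surjection $M_g^*\to\sA_g$ which sends evaluation at a connected closed curve $X$ to the class of the normalization of $X$. The space $\sA_g$ is spanned by smooth curves of genus $g$. It is also spanned by $1$ if $g=0$, by the $d_n$ if $g=1$, and by the colorings of one trivalent graph with vertices $S_1$ if $g\geq2$.
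\end{lem}

\pf For $b\in\sA$, the function $F_b(X)=f(X\sqcup b)$ belongs to $M_g$. A connected closed diagram $G$ of genus $g$ defines a linear form $F\mapsto F(G)$ on $M_g$, by extracting a Taylor coefficient, and $F_b(G)=f(Gb)$. So any linear relation among these forms also holds among the diagrams in $\sA$. The statements now follow from Lemma \ref{Mg}, condition (b) and the expansion (\ref{torus}). \qed

\begin{lem}\label{bdd}
If all elements of $\sA_2$ are bounded, then so are all elements of $\sA$.
\end{lem}

\pf Every torus is the normalization of a nodal curve of genus two. So $\sA_1\subset\sA_2$, and the $d_n$ are bounded. By Lemma \ref{Ag}, it remains to treat a colored trivalent graph $G$ with vertices $S_1$.

Write $G=P^*\#F$. Here $F$ is the disjoint union of the vertices, and $P$ is a disjoint union of copies of $S_0$, one for each edge. By (\ref{loc}) and the Cauchy--Schwarz inequality,
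$$|f_a(G)|^2\leq f_a(P^*\#P)\,f_a(F^*\#F).$$
Now $P^*\#P$ is a product of elements $d_n$, and $F^*\#F$ is a product of elements $\Theta(l,m,n)$. Both are bounded, so $G$ is bounded. \qed

\begin{prop}\label{ens}
If all elements of $\sA_2$ are bounded, then the conclusion of Theorem \ref{mt2} holds. Moreover, each $Z_\chi$ is given by an algebra homomorphism $\chi:\sA\to\C$.
\end{prop}

\pf By Lemma \ref{bdd}, the completion of $\sA$ in the operator norm is a commutative unital $C^*$-algebra, and $f$ is a state on it. Let $\Omega$ be its spectrum. Then $f=\int_\Omega\chi\,d\mu(\chi)$ for a probability measure $\mu$.

For $\chi\in\Omega$, let $Z_\chi(X)$ be the value of $\chi$ on the normalization of $X$. This function is multiplicative and satisfies (b). Its restriction to connected curves of genus $g$ is given by the linear map $M_g^*\to\sA_g\to\C$, that is, by an element of $M_g$. So (a) holds. By (\ref{loc}), each $F^*\#F$ is a positive operator. Hence $\chi(F^*\#F)\geq0$ for all $F$.

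To deduce (c), let $\Sigma_i$ be as in Definition \ref{def}. Expanding in the sewing parameters writes $Z_\chi(\overline\Sigma_i\#\Sigma_j)$ as the convergent sum of the numbers $\chi(\Sigma_i^*\#\Sigma_j)$ over all colorings of the edges. Each coloring contributes a positive semidefinite matrix. Theorem \ref{mt1} now applies to $Z_\chi$. \qed

\bigskip

\noindent{\bf Proof of Theorem \ref{mt2}:} Let $X$ be a smooth closed curve of genus two, and put $b=X^*X\in\sA$. By assumption $f(b^n)\leq C^n$ for some $C$. When $n$ is a power of two, repeated use of the Cauchy--Schwarz inequality gives
$$f_a(b)\leq f_a(b^n)^{1/n}\leq\left(\frac{f((a^*a)^2)^{1/2}}{f(a^*a)}\right)^{1/n}f(b^{2n})^{1/2n}.$$
Letting $n\to\infty$, we get $f_a(b)\leq C$. So $X$ is bounded. These curves span $\sA_2$, and Proposition \ref{ens} applies. \qed

\bigskip

For Theorem \ref{mt3} we need a lemma on modular forms of genus two. If $\Sigma$ is a rigged torus with two legs, let $\Sigma[n]$ be the diagram obtained by joining the legs by an edge of color $n$.

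\begin{lem}\label{cusp}
Let $c=24k$ and $F\in M_2$. Suppose that $F(\Theta(l,m,n))\geq0$ for all $l,m,n$. Suppose also that $F(\Sigma[n])=0$ for all $\Sigma$ and all $n\leq k$. Then $F=0$.
\end{lem}

\pf Assume that $F\neq0$. Let $m$ be its order of vanishing along the divisor of irreducible nodal curves. This is the least integer for which $F(\Sigma[m])\neq0$ for some $\Sigma$, so $m>k$. As the leading coefficient of $F$ along the divisor, $F(\Sigma[m])$ depends on the two coordinates only through their first derivatives, as in (R2).

Let $g(t,\tau)$ be this coefficient for the torus $T_\tau$ with legs at $t$ and $0$ and flat coordinates. Then $g$ is not identically zero. It is holomorphic off the lattice, is elliptic in $t$, and satisfies (\ref{mod}) with weight $2m$.

In the diagram $S_1^*\#S_1$, sew the edges at $\infty$ and $0$ with parameters $q_2$ and $q_1$. This gives the torus with $q=q_1q_2$, with legs at $t=\log q_1$ and $0$. The two coordinates agree to first order with flat ones, up to sign. So for $0<|q_1|,|q_2|<1$,
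\begin{equation}\label{theta}
\sum_{l,n\geq0}F(\Theta(l,m,n))\,q_2^lq_1^n=\pm(q_1q_2)^k\,g(t,\tau).
\end{equation}

Take $q_1=q_2=e^{\pi i\tau}$, with $\tau$ on the imaginary axis. By modularity,
$$g(\pi i\tau,\tau)=\tau^{-2m}g(\pi i,-1/\tau).$$
Put $\tilde q=e^{-2\pi i/\tau}$. Then $\tilde q^{\,k}g(\pi i,-1/\tau)$ is a power series in $\tilde q$. Its $n$-th coefficient is the value of $F$ on a sphere with four legs, joined in pairs by edges of colors $n$ and $m$. For $n<m$ this coefficient vanishes, since sewing the other edge first gives diagrams of the form $\Sigma[n]$. Therefore
$$g(\pi i\tau,\tau)=O\big(\tau^{-2m}\tilde q^{\,m-k}\big),$$
which tends to 0 as $\tau\to0$ because $m>k$.

So the left side of (\ref{theta}) tends to 0 as $q_1=q_2$ increases to 1. Its coefficients are nonnegative, so they all vanish. Hence $g=0$, a contradiction. \qed

\bigskip

\noindent{\bf Proof of Theorem \ref{mt3}:} Let $v_n$ be the dimension of the weight $n$ space of the Virasoro subalgebra of $E$. By (\ref{torus}), the hypothesis says that $f(d_n)=v_n$ for $n\leq k$.

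Fix $n\leq k$. The spheres with one leg and arbitrary coordinates have the blocks $(\1,U_E(\rho)\,\cdot\,)$. On $E_n$, these span the pairings with the Virasoro vectors of weight $n$. Choose linear combinations $e_1,\dots,e_{v_n}$ of such spheres, with a leg of color $n$, whose blocks are orthonormal.

By (b), a closed diagram of genus zero equals the scalar computed in $E$. So $e_i^*e_l=\delta_{il}$ in $\sA$. It follows that $\id_n-\sum_ie_ie_i^*$ is a projection in $\sC$ of trace $f(d_n)-v_n=0$. Since the trace is faithful,
\begin{equation}\label{vir}
\id_n=\sum_{i=1}^{v_n}e_ie_i^*\qquad(n\leq k).
\end{equation}
In particular, $d_n=v_n$ in $\sA$ for $n\leq k$.

For $b\in\sA$, the function
$$f(T_\tau\sqcup b)=\sum_{n\geq0}f(d_nb)q^{n-k}$$
is a polynomial in $j$. It is determined by its terms with $n\leq k$, so it equals $f(b)J_k(\tau)$. Hence $\sA_1=\C$. By (\ref{vir}), each diagram $\Sigma[n]$ with $n\leq k$ lies in $\sA_1$, and so it is a scalar.

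For $0\neq a\in\sA$, let $F^a\in M_2$ be the function $X\mapsto f_a(X)$. We claim that the $F^a$ form a bounded subset of the finite dimensional space $M_2$. Otherwise, for some sequence with $\|F^a\|\to\infty$, the forms $F^a/\|F^a\|$ converge to a nonzero $F$. By (\ref{loc}), $F(\Theta(l,m,n))\geq0$. For $n\leq k$ the number $F^a(\Sigma[n])$ does not depend on $a$, so $F(\Sigma[n])=0$. This contradicts Lemma \ref{cusp}.

Thus all elements of $\sA_2$ are bounded, and Proposition \ref{ens} applies. If $Z_\chi$ is the partition function of $V$, then $\dim V_n=\chi(d_n)=v_n$ for $n\leq k$. So $V$ is extremal.

Now let $k=1$. Each such $V$ is holomorphic of central charge 24 with $V_1=0$. By \cite[Theorem 1.1]{DJJR}, every VOA with these properties is isomorphic to $V^{\natural}$. Hence every $Z_\chi$ is the partition function of $V^{\natural}$, and so is $Z$. \qed

\bigskip

We close with an application to small central charges.

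\begin{cor}
Let $Z$ satisfy the hypotheses of Theorem \ref{mt2} with $c=8$, $16$ or $24$. Then $Z$ is a convex combination of partition functions of the $1$, $2$ or $71$ known holomorphic VOAs of that central charge.
\end{cor}

\pf These lists are complete by \cite{DM}, by \cite{MS} and the work cited there, and by \cite{DJJR}. So the $Z_\chi$ take only finitely many values, and the integral is a finite sum. \qed

\end{document}
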